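\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[Collapsing and finiteness of Calabi-Yau threefolds]{Collapsing of Calabi-Yau threefolds and finiteness of deformation types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
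We prove Yau's finiteness conjecture for Calabi-Yau threefolds which admit a degeneration with one-dimensional essential skeleton. These are the degenerations along which the Ricci-flat metrics are expected to collapse to an interval. No fibration is assumed, and no bound on the degree or on the topology. In particular, only finitely many deformation types of Calabi-Yau threefolds have a projective Tyurin degeneration. The proof shows that every ample class on a very general fibre is a sum of nef classes of universally bounded volume.
\end{abstract}
\maketitle

\section{Introduction}

In this paper a Calabi-Yau threefold is a smooth complex projective threefold $X$ with $K_X\sim 0$ and $H^1(X,\cO_X)=0$. By \cite{Ya}, each ample class on $X$ contains a Ricci-flat K\"ahler metric. A well-known conjecture of Yau predicts that Calabi-Yau threefolds fall into finitely many deformation types. Those which carry an ample line bundle $L$ with $L^3$ below a given bound form a bounded family \cite{KoMa} (see \cite{Bi2} for much more general results). So the problem is to find such a line bundle.

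Progress on the conjecture has come mainly from fibrations. Gross \cite{Gr} proved birational boundedness for elliptic Calabi-Yau threefolds, and Filipazzi, Hacon and Svaldi \cite{FHS} improved this to boundedness. Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} then showed that all fibred Calabi-Yau threefolds are bounded. These results do not apply to a threefold without a fibration, for instance one of Picard number one.

A second source of structure is the collapsing of Ricci-flat metrics under a degeneration $X_t$, $t\to 0$, of the complex structure. The basic invariant of a degeneration is the dimension $d\in\{0,1,2,3\}$ of its essential skeleton (see \S 2.1). For a meromorphic family of holomorphic volume forms, $|\int_{X_t}\Omega_t\wedge\overline{\Omega}_t|$ is comparable to a power of $|t|$ times $|\log|t||^{d}$ \cite{BJ}. If $d\geq 1$, the Ricci-flat metrics in a fixed ample class have constant volume and diameter of order $|\log |t||^{1/2}$ \cite{LT}, and thus they collapse.

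The case $d=3$ is the subject of the SYZ conjecture \cite{SYZ}, \cite{KS}. Zhang \cite{Zh} constructed special lagrangian fibrations on collapsed regions of bounded curvature, and Li \cite{Li} and Blum and Liu \cite{BL} have shown that such fibrations fill almost all of the volume. Engel and Mauri \cite{EM} combined these tori with \cite{EFGMS} to prove finiteness for hyperk\"ahler manifolds of fixed dimension with $b_2\geq 5$. Their argument uses hyperk\"ahler rotation, which is not available for threefolds. In the case $d=1$ the metrics are expected to collapse to an interval, and Sun and Zhang \cite{SZ} described this collapse for a class of hypersurfaces. Our first result says that the existence of a degeneration with $d=1$ already forces finiteness.

\begin{theorem}\label{main}
There is a constant $V$ with the following property. If a Calabi-Yau threefold $X$ is a fibre of a degeneration whose essential skeleton has dimension one, then $X$ is deformation equivalent to a Calabi-Yau threefold with an ample line bundle $L$ such that
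$$L^3\leq V.$$
Consequently such threefolds have only finitely many deformation types, and only finitely many diffeomorphism types.
\end{theorem}

The main examples are the \emph{Tyurin degenerations}. By this we mean a projective morphism $\cX\to\Delta$ from a complex manifold with trivial canonical bundle to a disc, such that the fibres over $\Delta\setminus\{0\}$ are Calabi-Yau threefolds, and the central fibre is a reduced union of two smooth threefolds meeting transversally along a connected surface. Kawamata and Namikawa \cite{KN} showed how to construct Calabi-Yau threefolds by smoothing such unions. Tyurin \cite{Ty} proposed to study Calabi-Yau threefolds through the two halves. The quintic, which has no fibration, arises in this way.

\begin{corollary}\label{tyurin}
Only finitely many deformation types of Calabi-Yau threefolds occur in Tyurin degenerations.
\end{corollary}

\begin{remark}
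Projectivity cannot be dropped. Hashimoto and Sano \cite{HS} glued two projective threefolds along a K3 surface by automorphisms of infinite order, and obtained non-K\"ahler smoothings with arbitrarily large $b_2$. The earlier result closest to ours is due to Sano \cite{Sa}, who proved birational boundedness for anticanonical surfaces which form plt pairs of dimension three. This concerns the surface in one half, and does not control how two halves are glued. According to Doran, Harder and Thompson \cite{DHT}, Tyurin degenerations should be mirror to K3 fibrations. Thus Corollary \ref{tyurin} is a mirror counterpart of the K3 fibred case of \cite{EFGMS}. Our proof does not use that work.
\end{remark}

\begin{remark}
Theorem \ref{main} does not settle Yau's conjecture in general. It says nothing about a deformation type all of whose degenerations have $d\in\{0,2,3\}$. The constant $V$ comes from a compactness argument and is not explicit.
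\end{remark}

We deduce Theorem \ref{main} from a statement about all ample classes.

\begin{theorem}\label{split}
There is a constant $V$ with the following property. Let $X$ be a very general fibre of a degeneration of Calabi-Yau threefolds whose essential skeleton has dimension one. Then every ample line bundle on $X$ is numerically equivalent to a sum
$$L_0+M_1+\cdots+M_k,\qquad k\geq 0,$$
of line bundles, where $L_0$ is ample, the $M_i$ are nef, $L_0^3\leq V$ and $M_i^3\leq V$.
\end{theorem}

The idea of the proof comes from the collapsing picture. Over a general point of the limit interval, $X_t$ should look like a small circle bundle over a K3 or abelian surface $\Sigma$. The K\"ahler class of $\Sigma$ should vary piecewise linearly along the interval, as in the Duistermaat-Heckman formula and in \cite{SZ}. We construct this broken line algebraically from an ample class $L$, and use no metric estimates. Each end of the line is governed by a Mori fibre space, which gives a polarization of $\Sigma$ of bounded degree. The two polarizations can be arbitrarily far apart, and this is the main difficulty. Using the concavity of the line and the Hodge index theorem, we show that a large line nevertheless has a bounded integral summand. This summand is a nef class on the central fibre, and it deforms to $X$ because $H^2(X,\cO_X)=0$.

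Section 2 collects facts on minimal models and on surfaces. In \S 3 we attach a broken line to an ample class, and in \S 4 we bound its two ends. The splitting of large broken lines is proved in \S 5. The results above are derived in \S 6.

\section{Preliminaries}

We use the terminology of \cite{KM} and \cite{Ko2} for singularities of pairs. Numerical equivalence is written $\equiv$. A constant is called \emph{universal} if it depends on nothing. Throughout,
$$r=\mathrm{lcm}(1,2,\dots,20).$$

\subsection{Degenerations}
A \emph{degeneration} is a smooth projective family of Calabi-Yau threefolds over $C\setminus\{0\}$, where $C$ is a smooth algebraic curve and $0\in C$. We allow ourselves to shrink $C$ around $0$ and to make finite base changes. A \emph{minimal model} is a normal, flat and projective extension $\pi:\cX\to C$ such that the central fibre $X_0$ is reduced, $(\cX,X_0)$ is log canonical, and $K_{\cX}\sim 0$.

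After a base change there is a $\Q$-factorial minimal model with $(\cX,X_0)$ dlt, by semistable reduction and \cite{Fu}. The dual complex of its central fibre is the \emph{essential skeleton} \cite{NX}. It is identified with the space of normalized quasi-monomial valuations of log discrepancy zero for $(\cX,X_0)$, and this space is the same for all minimal models. Its dimension does not change under base change.

A minimal model is klt, so it has rational singularities. By \cite{Ko1}, the sheaves $R^i\pi_*\cO_{\cX}\cong R^i\pi_*\omega_{\cX}$ are torsion free, and hence they vanish for $i=1,2$. Let $\Delta$ be a small disc around $0$, so that $\cX_\Delta=\pi^{-1}(\Delta)$ retracts onto $X_0$. The exponential sequence gives
\begin{equation}\label{exp}
H^1(X_0,\Z)=0,\qquad \Pic(\cX_\Delta)\cong H^2(X_0,\Z).
\end{equation}

\subsection{Ample models}
We need two cases of the existence and finiteness of ample models.

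\begin{theorem}[{\cite[Corollaries 1.1.5 and 1.1.7]{BCHM}}]\label{bchm}
Let $Y$ be a klt variety, projective over a quasi-projective variety $U$. Let $G_t=G+tG'$, $t\in[a,b]$, where $G,G'$ are $\Q$-Cartier $\Q$-divisors. Assume one of the following, all notions being relative to $U$.
\begin{itemize}
\item[i)] $K_Y\sim 0$, $a,b\in\Q$, and all $G_t$ are big.
\item[ii)] $G$ is ample, $G'=K_Y$ is not pseudo-effective, $a=0$, and $b$ is the largest $t$ for which $G_t$ is pseudo-effective.
\end{itemize}
Then every $G_t$ has an ample model. Moreover $b\in\Q$, and finitely many rational points divide $[a,b]$ into intervals, in the interior of each of which the ample model is a fixed birational contraction $Y'$ of $Y$. At an endpoint $t$ of such an interval, $Y'$ has a morphism with connected fibres onto the ample model of $G_t$, and the transform of $G_t$ is the pull-back of an ample $\Q$-divisor.
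\end{theorem}

If $G_t$ is big, the prime divisors contracted on its ample model are those contained in the augmented base locus $\mathbf{B}_+(G_t)$.

\subsection{K3 and abelian surfaces}
Let $\Sigma$ be a projective K3 surface or an abelian surface. An irreducible curve of negative square on $\Sigma$ is a $(-2)$-curve. A negative definite set of such curves spans a sum of ADE lattices of rank at most $19$, so its discriminant group is killed by $r$. A nef class in $\NS(\Sigma)$ contains an effective divisor, and twice this divisor is base point free (see \cite{Hu} for K3 surfaces).

For a class $H$ with $H^2>0$, the Hodge index theorem shows that
$$\|x\|_H^2=\frac{2(x\cdot H)^2}{H^2}-x^2$$
is a positive definite quadratic form, and that $|x\cdot x'|\leq\|x\|_H\|x'\|_H$. If $H$ is integral and $R$ is an irreducible curve with $R\cdot H>0$, then $\|R\|_H\leq 2R\cdot H$. Hence
\begin{equation}\label{norm}
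\|x\|_H\leq 2\,x\cdot H\quad\text{for $H$ integral and ample, and $x$ pseudo-effective.}
\end{equation}
Applying the inequality $|H\cdot H'|\leq \|H\|_u\|H'\|_u$, we also get
\begin{equation}\label{three}
u^2\,(H\cdot H')\leq 2(u\cdot H)(u\cdot H')\quad\text{for $u,H,H'$ in the positive cone.}
\end{equation}

\begin{lemma}\label{ample}
There is a universal integer $m_0$ with the following property. If $H_0\in\NS(\Sigma)$ is nef and big, then $m_0H_0-\Theta$ is ample for some effective integral divisor $\Theta$ supported on the curves orthogonal to $H_0$.
\end{lemma}

\begin{proof}
These curves form an ADE configuration. Define $\Theta$ by requiring $\Theta\cdot R=-r$ for each of them. Then $\Theta$ is integral and effective, and $\|\Theta\|_{H_0}^2=-\Theta^2$ is universally bounded. Any other irreducible curve $R$ has $|\Theta\cdot R|\leq 2\|\Theta\|_{H_0}R\cdot H_0$. By Nakai's criterion, any $m_0>2\|\Theta\|_{H_0}$ works.
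\end{proof}

The next lemma uses reduction theory in the manner of Sterk \cite{St}.

\begin{lemma}\label{involution}
Let $\iota$ be an involution of $\Sigma$ which acts by $-1$ on the holomorphic $2$-form. Let $\alpha$ be a rational, nef and big class with $\iota^*\alpha=\alpha$. Then $\alpha$ is a positive rational combination of nonzero, nef, $\iota$-invariant classes $c_1,\dots,c_q\in\NS(\Sigma)$, where $q$ and all $c_i\cdot c_j$ are universally bounded.
\end{lemma}

\begin{proof}
The invariant lattice $N\subset H^2(\Sigma,\Z)$ is orthogonal to the $2$-form. So it lies in $\NS(\Sigma)$, and it is hyperbolic because $\alpha\in N_\Q$. As $H^2(\Sigma,\Z)$ is unimodular, the discriminant group of $N$ is killed by $2$. Thus $N$ lies in one of finitely many isometry classes.

For each class fix a cone $\Pi$, spanned by finitely many lattice vectors of the closed positive cone, whose images under the isometry group cover the positive cone \cite[Chapter II]{AMRT}. We identify $N$ with its model so that $\alpha\in\Pi$. It suffices to show that there are only finitely many possibilities for the cone $\Pi'$ of nef classes in $\Pi$, and that they are rational polyhedral. The $c_j$ are then chosen among fixed generators of $\Pi'$.

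The cone $\Pi'$ is cut out of $\Pi$ by inequalities $x\cdot v\geq 0$, where $v=R+\iota R$ for a $(-2)$-curve $R$, and $-8\leq v^2<0$. If $v$ does not change sign on $\Pi$, its inequality defines $\Pi$ or a face of $\Pi$. Otherwise there are generators $x,x'$ of $\Pi$ with $v\cdot x>0>v\cdot x'$. The Gram determinant of $x,x',v$ is nonnegative, which gives
$$2(x\cdot x')\,|v\cdot x|\,|v\cdot x'|\leq |v^2|\,(x\cdot x')^2.$$
Since $x\cdot x'>0$, the nonzero integers $v\cdot x$ and $v\cdot x'$ are bounded. So $\|v\|_{x+x'}$ is bounded, and $v$ lies in a finite set which depends only on $\Pi$.
\end{proof}

\section{The broken line of an ample class}

In this section we degenerate a polarized Calabi-Yau threefold into two halves. We then describe nef classes on each half by broken lines in the N\'eron-Severi space of the common surface.

\begin{definition}
An \emph{anticanonical pair} is a projective plt pair $(W,S)$ of dimension three, where $S$ is a $\Q$-Cartier prime divisor and $K_W+S\sim 0$.
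\end{definition}

\begin{lemma}\label{pair}
Let $(W,S)$ be an anticanonical pair. Then $W$ has canonical singularities, $S$ has Du Val singularities, the minimal resolution of $S$ is a K3 or abelian surface, and $rS$ is Cartier.
\end{lemma}

\begin{proof}
The discrepancies of exceptional divisors over $(W,S)$ are integers greater than $-1$, so $W$ is canonical. By adjunction $S$ is normal, and it is klt with respect to the different. The different is integral, because $K_W+S$ is Cartier, and therefore it is zero. So $S$ is Du Val and $K_S\sim 0$.

Let $i$ be the Cartier index of $S$ at a point $x\in S$. Let $W^\sharp$ be the index one cover of the germ of $W$ at $x$, and $S^\sharp$ the preimage of $S$. Then $(W^\sharp,S^\sharp)$ is plt and $K_{W^\sharp}+S^\sharp$ is Cartier. As above, $S^\sharp$ is a normal germ, and a generator of $\omega_S$ pulls back to a generator of $\omega_{S^\sharp}$. Thus $S^\sharp\to S$ is a connected cyclic cover of degree $i$, \'etale away from $x$. So $\Z/i$ is a quotient of the first homology of the link of $x$ in $S$. This is the discriminant group of the corresponding ADE lattice, and hence $i$ divides $r$.
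\end{proof}

\begin{lemma}\label{two}
Consider a degeneration which has a $\Q$-factorial dlt minimal model with one-dimensional dual complex. Let $L$ be an ample $\Q$-divisor on the generic fibre. Then there is a minimal model $\cX$ with the following properties.
\begin{itemize}
\item[i)] $L$ extends to a relatively ample $\Q$-divisor $\cL$.
\item[ii)] $X_0$ has two components $W,W'$. If $S=W\cap W'$, then $(W,S)$ and $(W',S)$ are anticanonical pairs.
\item[iii)] The normal classes $S|_S$ of $S$ in $W$ and in $W'$ have sum numerically zero.
\end{itemize}
\end{lemma}

\begin{proof}
Start from the dlt model. Its dual graph is a tree, by (\ref{exp}) and Mayer-Vietoris. The non-klt locus of a projective dlt pair with trivial log canonical class has at most two connected components \cite[Proposition 5.1]{KK}. Applying this to the components of $X_0$, we see that every vertex has valence at most two. So the skeleton is an interval.

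Let $W,W'$ be the components at its ends, and let $G$ be the sum of the other components. As $G$ does not contain the whole fibre, it is very exceptional over $C$. By \cite[Theorem 3.4]{Bi1}, a minimal model program for $K_{\cX}+\epsilon G$ contracts exactly $G$. We obtain a $\Q$-factorial minimal model with central fibre $W+W'$.

Extend $L$ to a $\Q$-divisor $\overline L$ on this model. The divisors $\overline L+tW$, $t\in\R$, are big over $C$. Let $I$ be the set of $t$ for which $W$ is not contracted on the ample model, and define $I'$ in the same way for $W'$. These sets are open, by the description of contracted divisors through $\mathbf{B}_+$. They cover $\R$, because the ample model has a nonempty central fibre. The divisor $W$ is covered by curves on which $W\equiv -W'$ is negative, so $t\notin I$ for $t\gg 0$. Likewise $t\notin I'$ for $t\ll 0$. Since $\R$ is connected, $I\cap I'\neq\emptyset$.

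By Theorem \ref{bchm}, the ample model is constant on some open interval in $I\cap I'$. Call it $\cX$. It is a minimal model satisfying i), and $W$ and $W'$ are $\Q$-Cartier on it.

It follows that $W\cap W'$ has pure codimension two. Let $S$ be one of its components. Transversally to $S$ at a general point, $(\cX,W+W')$ is a log canonical surface germ with two boundary branches. So it is a cyclic quotient of a plane with its two axes \cite[Theorem 4.15]{KM}. The valuations of log discrepancy zero with centre $S$ therefore form an arc which joins $W$ to $W'$. This arc must be the whole interior of the skeleton.

Hence $W$, $W'$ and $S$ are the only log canonical centres of $(\cX,X_0)$. In particular $S=W\cap W'$, the pair $(\cX,W)$ is plt, and $W$ is normal. By adjunction \cite[Chapter 4]{Ko2}, the different on $W$ defines a plt pair with reduced part $S$. The different is integral, so it equals $S$, and $K_W+S\sim 0$. The same holds for $W'$.

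Finally, $W'|_W=cS$ and $W|_{W'}=cS$, where $c>0$ is the intersection number of the two branches in the surface germ. Thus $S$ is $\Q$-Cartier on both sides, and iii) follows from $(W+W')|_S\equiv 0$.
\end{proof}

Now fix an anticanonical pair $(W,S)$ and an ample $\Q$-divisor $A$ on $W$. Let $\Sigma$ be the minimal resolution of $S$. We apply Theorem \ref{bchm} to $A+tK_W\sim_\Q A-tS$, and list the endpoints and division points in decreasing order,
$$t_0>t_1>\dots>t_p=0,\qquad l_k=t_{k-1}-t_k.$$
Let $Z_k$ be the ample model at $t_k$, with its ample divisor $A_k$, and let $W_k$ be the ample model for $t_k<t<t_{k-1}$. We keep only the division points at which the model changes. There are morphisms
$$Z_{k-1}\longleftarrow W_k\longrightarrow Z_k.$$
Here $W_p=Z_p=W$ and $A_p=A$. The variety $T=Z_0$ has dimension at most two, and all the morphisms except $W_1\to T$ are birational. The divisor $-K_{W_k}$ is ample over $Z_{k-1}$, and $K_{W_k}$ is ample over $Z_k$.

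The divisor $S$ is not contracted on $W_1$, since $-K_{W_1}$ is ample over $T$. The locus $\mathbf{B}_+(A+tK_W)$ grows with $t$. So $S$ is not contracted on any $W_k$ or $Z_k$ with $k\geq 1$. Let $S_k\subset W_k$ be its transform. The pair $(W_k,S_k)$ is crepant birational to $(W,S)$, so it is an anticanonical pair, and $\Sigma$ is also the minimal resolution of $S_k$.

Let $e_k$ and $\alpha_k$ be the pull-backs to $\Sigma$ of the classes of $S_k$ and $A_k$. The $\alpha_k$ are nef, and
\begin{equation}\label{line}
e_k\in r^{-1}\NS(\Sigma),\qquad \alpha_k=\alpha_{k-1}+l_ke_k.
\end{equation}
The next lemma says that this broken line is concave.

\begin{lemma}\label{concave}
For $1\leq k<p$, the class $e_k-e_{k+1}$ is represented by a nonzero effective $\Q$-divisor $D_k$ such that $rD_k$ is integral.
\end{lemma}

\begin{proof}
On a common resolution of $W_k$ and $W_{k+1}$, let $E$ be the pull-back of $S_k$ minus the pull-back of $S_{k+1}$. It is exceptional over $Z_k$, and $-E$ is nef over $Z_k$. By the negativity lemma $E\geq 0$, and $rE$ is Cartier by Lemma \ref{pair}. We obtain $D_k$ by restricting $E$ to a resolution of the transform of $S$ and pushing forward to $\Sigma$.

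Suppose that $W_k\to Z_k$ contracts a curve. This curve is $S_k$-negative, so it lies in $S_k$. Its transform $R\subset\Sigma$ has $\alpha_k\cdot R=0$ and $e_k\cdot R<0$. Since $\alpha_{k+1}$ is nef, $e_{k+1}\cdot R\geq 0$, and so $D_k\neq 0$.

Otherwise $W_k=Z_k$, and $W_{k+1}\to W_k$ contracts a curve. We may then regard $E$ as a $\Q$-Cartier divisor on $W_{k+1}$. The curve is $S_{k+1}$-positive and $E$-negative. So $E$ meets $S_{k+1}$, and again $D_k\neq 0$.
\end{proof}

Conversely, other broken lines with the same slopes give line bundles on $W$.

\begin{proposition}\label{build}
Let $B$ be a nef line bundle on $T$, with pull-back $\beta_0\in\NS(\Sigma)$. Let $n_1,\dots,n_p\in r\Z$ be nonnegative, and put $\beta_k=\beta_{k-1}+n_ke_k$. Assume for each $k$ that $\beta_k$ is nef, and that $\beta_k\cdot R=0$ for every curve $R\subset\Sigma$ with $\alpha_k\cdot R=0$. Then there is a nef line bundle $M$ on $W$ whose pull-back to $\Sigma$ has class $\beta_p$, and
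\begin{equation}\label{volume}
M^3=3\sum_{k=1}^p\int_0^{n_k}(\beta_{k-1}+se_k)^2\,ds.
\end{equation}
The numerical class of $M$ depends linearly on the class of $B$ and on the $n_k$, and it vanishes only if all of these vanish. When the construction is extended to rational data by scaling, $(A_0,l_1,\dots,l_p)$ gives $A$.
\end{proposition}

\begin{proof}
We construct nef line bundles $M_k$ on $Z_k$ which pull back to $\beta_k$, starting from $M_0=B$. Given $M_{k-1}$, let $N_k$ be the sum of its pull-back to $W_k$ and the Cartier divisor $n_kS_k$. Then $N_k$ is nonnegative on curves which are not contained in $S_k$. It is nonnegative on curves in $S_k$ because $\beta_k$ is nef. Every curve contracted by $W_k\to Z_k$ lies in $S_k$, and its transform on $\Sigma$ is orthogonal to $\alpha_k$. So $N_k$ is numerically trivial over $Z_k$.

Since $S_k$ is not contracted, locally over $Z_k$ there is an effective $\Q$-divisor $G\sim_\Q S_k$ which does not contain $S_k$. For small $\epsilon>0$ the pair $(W_k,(1-\epsilon)S_k+\epsilon G)$ is klt and has trivial log canonical class. By the relative base point free theorem \cite[Theorem 3.24]{KM}, all large multiples of $N_k$ are pulled back from line bundles on $Z_k$. Hence $N_k$ itself is the pull-back of a line bundle $M_k$.

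Put $M=M_p$. Formula (\ref{volume}) follows by expanding $N_k^3$ and using $\dim T\leq 2$. If $M_k\equiv 0$, then $n_k=0$ and $M_{k-1}\equiv 0$, because $N_k$ is the sum of a nef class and $n_kS_k$. The other assertions follow directly from the construction.
\end{proof}

\section{Estimates at the end of the line}

We keep the notation of \S 3. The purpose of this section is to bound the beginning of the broken line with respect to a suitable polarization of $\Sigma$. As in \cite{Sa}, we argue according to the dimension of the base of $f:W_1\to T$. Note that $\Sigma\to T$ is surjective, since $S_1$ is ample over $T$.

\begin{proposition}\label{end}
There is a universal constant $C_0$ with the following property. There are numerically nontrivial nef line bundles $B_1,\dots,B_q$ on $T$, with $0\leq q\leq C_0$, such that $A_0\equiv\sum a_jB_j$ for positive rational numbers $a_j$. Moreover, if $b_j\in\NS(\Sigma)$ is the pull-back of $B_j$, there is an ample class $H\in\NS(\Sigma)$ such that
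$$H^2,\quad H\cdot b_j,\quad e_1\cdot H,\quad e_1\cdot b_j$$
are all at most $C_0$.
\end{proposition}

No lower bound is claimed for the numbers involving $e_1$. We first prove an estimate for the case of a curve.

\begin{lemma}\label{threshold}
Assume $\dim T=1$, and let $g\in\NS(\Sigma)$ be the class of a fibre. If $k\in\Z$ and $e_1-kg$ is big, then $k$ is bounded above by a universal constant.
\end{lemma}

\begin{proof}
A general fibre $F$ of $f$ is a del Pezzo surface with Du Val singularities, and $S_1\cap F$ is a smooth connected anticanonical curve. The genus of $T$ is at most one, since $\Sigma$ maps onto $T$. The sheaf $\cO_{W_1}(S_1)$ is Cohen-Macaulay \cite[Corollary 5.25]{KM}. So its quotient by $\cO_{W_1}$ is $\cO_{S_1}(G)$ for a Weil divisor $G$, whose pull-back to $\Sigma$ has class $e_1$. As $R^1f_*\cO_{W_1}=0$, there is an exact sequence
\begin{equation}\label{sequence}
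0\longrightarrow\cO_T\longrightarrow f_*\cO_{W_1}(S_1)\longrightarrow f_*\cO_{S_1}(G)\longrightarrow 0.
\end{equation}

Let $P$ be the $\Q$-divisor on $\Sigma$ obtained from the pull-back of $G-kF|_{S_1}$ by subtracting the negative part of its Zariski decomposition. It is nef and big. By the Kawamata-Viehweg theorem for surfaces, which needs no normal crossing assumption \cite{Sak}, the divisors $\lceil P\rceil$ and $\lceil P\rceil+F|_\Sigma$ have no higher cohomology. Riemann-Roch gives
$$h^0(\lceil P\rceil+F|_\Sigma)=h^0(\lceil P\rceil)+\lceil P\rceil\cdot g\geq P\cdot g>0.$$
The push-forward of $\lceil P\rceil$ to $S_1$ is at most $G-kF|_{S_1}$. So $f_*\cO_{S_1}(G)$ contains a line bundle of degree $k-1$. By (\ref{sequence}), $f_*\cO_{W_1}(S_1)$ contains a bundle of rank two and degree $k-1$. Put $k'=\lfloor (k-2)/2\rfloor$. Riemann-Roch on $T$ yields an effective divisor $D\sim S_1-k'F$.

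We may assume $k'>0$, and then $D$ does not contain $S_1$. Del Pezzo surfaces with Du Val singularities, together with two anticanonical divisors, form a bounded family. Hence there is a universal rational $\epsilon\in(0,1)$ such that $(W_1,(1-\epsilon)S_1+\epsilon D)$ is klt on the general fibre. Its log canonical class is $\Q$-linearly equivalent to $-\epsilon k'F$. By the canonical bundle formula \cite{Am}, this class is the pull-back of the sum of $K_T$, an effective divisor and a nef divisor. Therefore $-\epsilon k'\geq -2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{end}]
It is enough to obtain the bounds with a nef and big class $H_0\in\NS(\Sigma)$ in place of $H$, provided that every curve orthogonal to $H_0$ is contracted by $\Sigma\to T$. Indeed, $e_1$ is nonnegative on such curves. So the ample class $H=m_0H_0-\Theta$ of Lemma \ref{ample} satisfies
$$H^2\leq m_0^2H_0^2,\qquad H\cdot b_j\leq m_0\,H_0\cdot b_j,\qquad e_1\cdot H\leq m_0\,e_1\cdot H_0.$$

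\emph{The case $\dim T=0$.} Take $q=0$ and $H_0=re_1$. The variety $W_1$ is a Fano threefold with canonical singularities, so $e_1^2=(-K_{W_1})^3$ is universally bounded \cite{KMMT}.

\emph{The case $\dim T=1$.} Take $q=1$ and $B_1$ of degree one. Then $b_1=g$ and $1\leq e_1\cdot g=K_F^2\leq 9$. The class $e_1-kg$ is big for $k\ll 0$. Let $k$ be the largest integer for which it is big, and let $P$ be the positive part of its Zariski decomposition. Then $r^2P$ is integral and $P\cdot g\leq 9$. If $P^2>2P\cdot g$, then $P-g$ has positive square and is positive on $P$, so it is big. This contradicts the choice of $k$. Hence $P^2\leq 18$, and
$$e_1\cdot P=P^2+kP\cdot g\leq 18+9\max(k,0).$$
By Lemma \ref{threshold}, the class $H_0=r^2P+g$ has the required properties.

\emph{The case $\dim T=2$.} The general fibre of $f$ is a rational curve, which meets $S_1$ in two points. So $\Sigma\to T$ has degree two. Its covering involution $\iota$ is biregular, because $\Sigma$ is a minimal surface of Kodaira dimension zero. The $2$-form of $\Sigma$ is the residue of a $3$-form on $W_1$ with a simple pole along $S_1$. By the residue theorem on the fibres, $\iota$ acts on it by $-1$.

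Apply Lemma \ref{involution} to $\alpha_0$. Each $c_j$ is orthogonal to the curves contracted by $\Sigma\to T$, since $\alpha_0$ is. So an effective divisor of class $c_j$ descends to a Cartier divisor on the Stein factorization of $\Sigma\to T$, which has Du Val singularities. Let $B_j$ be its norm on $T$. Then $b_j=2c_j$, and $A_0$ is numerically a positive combination of the $B_j$. Taking norms of sections shows that $2B_j$ is base point free. Put $H_0=\sum b_j$. Only an upper bound for $e_1\cdot b_j$ remains to be proved.

Let $\Gamma\in|2B_j|$ be general, and let $Y=f^{-1}(\Gamma)$. The curve $\Gamma$ is smooth. The divisor $\sum B_i$ is ample, so the number $h$ of components of $\Gamma$ is at most $\Gamma\cdot\sum B_i$. Thus $h$ and $\Gamma^2$ are universally bounded. The surface $Y$ has Du Val singularities and $h$ components, each birationally ruled over a component of $\Gamma$. Hence $K_Y^2\leq 8h$. By adjunction,
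$$K_Y^2=K_{W_1}^2\cdot Y+2K_{W_1}\cdot Y^2=2\,e_1\cdot b_j-4\Gamma^2.$$
Therefore $e_1\cdot b_j\leq 4h+2\Gamma^2$.
\end{proof}

\section{Splitting of broken lines}

Joining the broken lines of the two halves produces the following data on a K3 or abelian surface $\Sigma$.

\begin{condition}\label{data}
We are given classes with the following properties.
\begin{itemize}
\item[i)] The classes $b_1,\dots,b_q$ and $b'_1,\dots,b'_{q'}$ in $\NS(\Sigma)$ are nonzero and nef, and $q,q'\leq C_0$.
\item[ii)] The classes $e_1,\dots,e_m$ lie in $r^{-1}\NS(\Sigma)$. Each $e_k-e_{k+1}$ is the class of an effective $\Q$-divisor $D_k$ with $rD_k$ integral, and $D_k=0$ for at most one $k$.
\item[iii)] The classes $H,H'\in\NS(\Sigma)$ are ample, and the numbers
$$H^2,\ \ H\cdot b_j,\ \ e_1\cdot H,\ \ e_1\cdot b_j,\qquad H'^2,\ \ H'\cdot b'_j,\ \ -e_m\cdot H',\ \ -e_m\cdot b'_j$$
are at most $C_0$.
\end{itemize}
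\end{condition}

Let $z=(x_j,n_k,x'_j)\in\R^{q+m+q'}$ be a vector with nonnegative entries, and let $|z|$ be the sum of the entries. For $0\leq k\leq m$ put
$$\beta_k(z)=\sum_j x_jb_j+\sum_{i\leq k}n_ie_i.$$
We call $z$ \emph{closed} if $\beta_m(z)=\sum x'_jb'_j$. We call $z$ \emph{nef} if it is closed and all $\beta_k(z)$ are nef. Nef vectors form a convex cone. By ii) and iii), $e_k\cdot H\leq C_0$ and $-e_k\cdot H'\leq C_0$ for all $k$. So a closed vector satisfies
\begin{equation}\label{degree}
\beta_k(z)\cdot H\leq C_0|z|,\qquad \beta_k(z)\cdot H'\leq C_0|z|.
\end{equation}

\begin{lemma}\label{test}
A closed vector $z$ is nef if $\beta_k(z)\cdot R\geq 0$ for all $1\leq k<m$ and all components $R$ of $D_k$.
\end{lemma}

\begin{proof}
Fix an irreducible curve $R$. Mark the indices $0$, $m$, and those $k$ for which $R$ is a component of $D_k$. At a marked index, $\beta_k(z)\cdot R\geq 0$. At any other index, $e_k\cdot R\geq e_{k+1}\cdot R$. So between two consecutive marked indices the numbers $\beta_k(z)\cdot R$ are values of a concave function, and they are nonnegative too.
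\end{proof}

\begin{proposition}\label{summand}
There is a universal constant $\lambda_0$ with the following property. Assume Condition \ref{data}, and let $y$ be a nef vector with positive entries and $|y|>\lambda_0$. Then there is a nef vector $z$ with entries in $r\Z$ such that $0<|z|\leq\lambda_0$ and $y-2z$ is nef.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples, with $\lambda_0$ replaced by $\nu=1,2,\dots$. All the data, including $\Sigma$, depend on $\nu$, and we omit this index. Rescale $y=(a_j,l_k,a'_j)$ so that $|y|=1$. We shall find, along a subsequence, a fixed $\epsilon>0$ and nonzero nef vectors $z$, with entries in $r\Z$ and $|z|$ bounded, such that $y-\epsilon z$ is nef. By convexity this is a contradiction for large $\nu$.

\emph{Step 1. Bounded classes.} Call a sequence of classes \emph{left bounded} if it is bounded in $\|\cdot\|_H$, \emph{right bounded} if it is bounded in $\|\cdot\|_{H'}$, and \emph{bounded} if both hold. Consider finitely many left bounded classes in $r^{-1}\NS(\Sigma)$, together with $H$. After passing to a subsequence, their intersection numbers do not depend on $\nu$. Then the linear relations among them do not depend on $\nu$ either, since these numbers determine the Gram matrix for the definite form $\|\cdot\|_H^2$. The same applies on the right. We pass to such subsequences without further comment.

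Write $\alpha_k=\beta_k(y)$, $s_k=l_1+\dots+l_k$ and $\ell=s_m$. Let $\alpha(s)$, $0\leq s\leq\ell$, be the piecewise linear path with $\alpha(s_k)=\alpha_k$. By (\ref{degree}) and (\ref{norm}), the classes $\alpha(s)$ are uniformly bounded. Condition ii) gives
\begin{equation}\label{green}
\alpha_k=(1-\theta)\alpha_0+\theta\alpha_m+E_k,\qquad \theta=s_k/\ell,
\end{equation}
where $E_k$ is the effective divisor $\ell^{-1}\sum_i\min(s_i,s_k)(\ell-\max(s_i,s_k))D_i$.

We may assume that $q,q'$ are constant, that $\ell$ converges, and that $a_j\to\bar a_j$ and $a'_j\to\bar a'_j$. An entry of $y$ is said to \emph{survive} if its limit is positive. All $b_j$ are left bounded. If $a_j$ survives, then $b_j$ is also right bounded, because $a_jb_j\cdot H'\leq\alpha_0\cdot H'\leq C_0$. The symmetric statements hold for the $b'_j$. Thus the nef classes
$$P=\sum\bar a_jb_j,\qquad P'=\sum\bar a'_jb'_j$$
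are bounded, and
\begin{equation}\label{limits}
\begin{gathered}
\|\alpha_0-P\|_H\to 0,\qquad \|\alpha_m-P'\|_{H'}\to 0,\\
\alpha_0\cdot H'\geq P\cdot H'-o(1),\qquad \alpha_m\cdot H\geq P'\cdot H-o(1).
\end{gathered}
\end{equation}
For the second line we have discarded the nonnegative terms which do not survive.

\emph{Step 2. The case $\ell\to 0$.} Here $P$ and $P'$ are not both zero. By ii) and iii), for all $k$ we have
\begin{equation}\label{short}
\begin{aligned}
\alpha_k\cdot c&\leq\alpha_0\cdot c+C_0\ell&&\text{for } c\in\{H,b_1,\dots,b_q\},\\
\alpha_k\cdot c&\leq\alpha_m\cdot c+C_0\ell&&\text{for } c\in\{H',b'_1,\dots,b'_{q'}\}.
\end{aligned}
\end{equation}
Take $k=m$ in the first line and $k=0$ in the second. With (\ref{limits}) we obtain
$$P\cdot P'\leq P^2,\qquad P\cdot P'\leq P'^2,\qquad P'\cdot H\leq P\cdot H,\qquad P\cdot H'\leq P'\cdot H'.$$
The last two inequalities show that $P$ and $P'$ are both nonzero. By the first two and the Hodge index theorem, they are proportional. The last two then give $P=P'$.

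This is a relation with positive coefficients among the surviving $b_j$ and $b'_j$. The space of relations among these classes is rational and independent of $\nu$. So there are fixed nonnegative $x_j,x'_j\in r\Z$, supported on the surviving indices, with
$$\beta:=\sum x_jb_j=\sum x'_jb'_j\neq 0.$$
The vector $z=(x_j,0,x'_j)$ is nef. Fix $\epsilon>0$ such that $y-2\epsilon z$ has nonnegative entries for large $\nu$. Then $\alpha_0-2\epsilon\beta$ and $\alpha_m-2\epsilon\beta$ are nef.

Both lines of (\ref{short}) apply to $\beta$, with $C_0|z|$ in place of $C_0$. So (\ref{green}) gives $E_k\cdot\beta\leq C_0|z|\ell$. Let $R$ be an irreducible curve. If $\beta\cdot R=0$, then $(\alpha_k-\epsilon\beta)\cdot R\geq 0$. If $\beta\cdot R\geq 1$, the coefficient of $R$ in $E_k$ is at most $C_0|z|\ell$. Since $R^2\geq-2$, it follows from (\ref{green}) that
$$(\alpha_k-\epsilon\beta)\cdot R\geq\epsilon\,\beta\cdot R-2C_0|z|\ell>0$$
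for large $\nu$, uniformly in $k$ and $R$. Thus $y-\epsilon z$ is nef, as required.

\emph{Step 3. Bounds for the slopes.} From now on $\ell$ has a positive limit. Let $0<s<\ell$ with $s_{k-1}\leq s\leq s_k$. By ii) and the nefness of $\alpha_0$ and $\alpha_m$, the classes
$$\frac{\alpha(s)}{s}-e_k\qquad\text{and}\qquad e_k+\frac{\alpha(s)}{\ell-s}$$
are pseudo-effective. If $s$ stays away from $0$ and $\ell$, their sum is bounded, and so $e_k$ is bounded by (\ref{norm}).

Choose $p$ with $s_{p-1}\leq\ell/2\leq s_p$. Then $e_p$ is bounded, and hence so are the numbers
$$\sum_{k<p}D_k\cdot H=(e_1-e_p)\cdot H,\qquad \sum_{k\geq p}D_k\cdot H'=(e_p-e_m)\cdot H'.$$
By ii), it follows that $m$ and the numbers of components of the $D_k$ are bounded. We may take these numbers and $p$ to be constant. The classes $e_k$ with $k\leq p$ and the components of $D_k$ with $k<p$ are left bounded. The classes $e_k$ and the components of $D_k$ with $k\geq p$ are right bounded.

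We may now assume that $y$ converges to a vector $\bar y=(\bar a_j,\bar l_k,\bar a'_j)$ with $|\bar y|=1$. Let $k_0$ and $k_1$ be the first and last indices for which $l_k$ survives. Then $k_0\leq p\leq k_1$. Taking for $s$ the midpoints of these two segments, we see that $e_{k_0}$ and $e_{k_1}$ are bounded. By ii) and (\ref{norm}), so are all $e_k$ with $k_0\leq k\leq k_1$.

\emph{Step 4. The vector $\bar y$ is closed.} Put $w=\sum\bar l_ke_k$ and $u=P+w$. These classes are bounded, and we must show that $u=P'$. By Step 3 and (\ref{limits}),
\begin{equation}\label{twolimits}
\|\alpha_{k_1}-u\|_H\to 0,\qquad \|\alpha_{k_1}-P'\|_{H'}\to 0.
\end{equation}
If $H\cdot H'$ is bounded, the two norms are uniformly equivalent. The constant $\|u-P'\|_H$ must then be zero.

So suppose that $H\cdot H'\to\infty$. By (\ref{twolimits}), $u$ lies in the closed positive cone, as does $P'$. Applying (\ref{three}) to the bounded class $u+P'$, we find that the constant $(u+P')^2$ is zero. Hence $u^2=u\cdot P'=P'^2=0$, and $(u-P')^2=0$.

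Since $s_{k_1}/\ell\to 1$, formulas (\ref{green}) and (\ref{limits}) give
$$u\cdot H=\lim\alpha_{k_1}\cdot H\geq P'\cdot H.$$
In the same way, $s_{k_0-1}\to 0$ gives $\alpha_{k_0-1}\cdot H'\geq P\cdot H'-o(1)$. Moreover $\|\alpha_{k_1}-\alpha_{k_0-1}-w\|_{H'}\to 0$ by Step 3. Therefore
$$P'\cdot H'=\lim\alpha_{k_1}\cdot H'\geq P\cdot H'+w\cdot H'=u\cdot H'.$$
Thus $u-P'$ is nonnegative on $H$ and nonpositive on $H'$. But a nonzero class of square zero has the same strict sign on all ample classes. So $u=P'$.

\emph{Step 5. Rational approximation.} For each component $R$ of $D_k$, define a linear form in $z=(x_j,n_i,x'_j)$ by
$$\phi_{k,R}(z)=\begin{cases}
\big(\sum_j x_jb_j+\sum_{i\leq k}n_ie_i\big)\cdot R,& k<p,\\[2pt]
\big(\sum_j x'_jb'_j-\sum_{i>k}n_ie_i\big)\cdot R,& k\geq p.
\end{cases}$$
On closed vectors it equals $\beta_k(z)\cdot R$. By Step 3, these finitely many forms are rational and independent of $\nu$. On vectors supported on the surviving entries, closedness is also a rational linear condition independent of $\nu$, since it involves only bounded classes.

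Let $\Phi$ be the set consisting of the forms $\phi_{k,R}$ and the coordinate functions. All of them are nonnegative on $y$, and hence on $\bar y$. By Step 4 and the density of rational points, there is a fixed closed vector $z\neq 0$ with entries in $r\Z$ such that each $\phi\in\Phi$ is positive on $z$ if $\phi(\bar y)>0$, and vanishes on $z$ if $\phi(\bar y)=0$. For a fixed small $\epsilon>0$ and large $\nu$, all forms in $\Phi$ are then nonnegative on $y-\epsilon z$. By Lemma \ref{test}, both $z$ and $y-\epsilon z$ are nef.
\end{proof}

\section{Proofs of Theorem \ref{main} and Theorem \ref{split}}

\begin{proof}[Proof of Theorem \ref{split}]
Put $V=3C_0^2\lambda_0^3$. Since $h^{2,0}(X)=0$, the lattice $\Lambda=H^2(X,\Z)/\mathrm{torsion}$ is the group of numerical classes of line bundles, and the monodromy acts on it through a finite group. After a base change, we may assume that this action is trivial and that there is a $\Q$-factorial dlt minimal model. Every class in $\Lambda$ is then represented by a $\Q$-divisor on the smooth family. So a class which is ample on one smooth fibre is ample on the generic fibre, and on the very general fibre $X$.

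Let $L\in\Lambda$ be ample on $X$, with $L^3>V$. By induction on $L^3$, it suffices to find a nef class $M\in\Lambda$ such that $M^3\leq V$, the class $L-M$ is ample, and $(L-M)^3<L^3$.

Take $\cX$, $\cL$ and $X_0=W\cup W'$ from Lemma \ref{two}. Apply \S 3 and \S 4 to $(W,S)$ with $A=\cL|_W$, and to $(W',S)$ with $A'=\cL|_{W'}$. We mark the data of the second half by primes. Both broken lines end at the pull-back of $\cL|_S$, and $e_p=-e'_{p'}$ by Lemma \ref{two} iii). Consider the slopes and lengths
$$e_1,\dots,e_p,-e'_{p'},\dots,-e'_1,\qquad l_1,\dots,l_p,l'_{p'},\dots,l'_1.$$
By Lemma \ref{concave} and Proposition \ref{end}, these slopes satisfy Condition \ref{data}, together with the classes $b_j,b'_j,H,H'$. By (\ref{line}), the lengths and the numbers $a_j,a'_j$ form a rational nef vector $y$ with positive entries.

Let $z$ be a rational nef vector such that, for every $k$ and every curve $R$,
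\begin{equation}\label{wall}
\beta_k(y)\cdot R=0\quad\text{implies}\quad\beta_k(z)\cdot R=0.
\end{equation}
Proposition \ref{build} attaches to $z$ nef classes $M_W(z)$ on $W$ and $M_{W'}(z)$ on $W'$, which depend linearly on $z$. They have the same pull-back to $\Sigma$, since $z$ is closed. For $z=y$ they are $A$ and $A'$. By (\ref{degree}) and the Hodge index theorem, every class on the broken line of $z$ has square at most $C_0^2|z|^2$. So (\ref{volume}) gives
\begin{equation}\label{cube}
M_W(z)^3+M_{W'}(z)^3\leq 3C_0^2|z|^3.
\end{equation}
For $z=y$ the left side is $L^3$. Hence $|y|>\lambda_0$.

Now let $z$ be given by Proposition \ref{summand}. Since $z$ and $y-2z$ are both nef, they both satisfy (\ref{wall}). Thus $M_W=M_W(z)$ and $M_{W'}=M_{W'}(z)$ are nef line bundles, not both numerically trivial, and $A-2M_W$ and $A'-2M_{W'}$ are nef.

The restrictions of $M_W$ and $M_{W'}$ to $S$ have the same class in $H^2(S,\Z)$. Indeed, if $\Sigma$ is a K3 surface, then $\Pic(S)$ embeds in $\NS(\Sigma)$. If $\Sigma$ is abelian, then $S=\Sigma$ and $H^2(S,\Z)$ has no torsion. By Mayer-Vietoris, the two first Chern classes come from a class in $H^2(X_0,\Z)$. By (\ref{exp}), this is the class of a line bundle $\cM$ on $\cX_\Delta$. Let $M\in\Lambda$ be its class on the smooth fibres.

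The classes $\cL-\cM$ and $\cL+j\cM$, for $j\geq 0$, are ample on $X_0$. So each of them is ample on nearby fibres, and hence on $X$. Thus $L-M$ is ample and $M$ is nef. Computing on $X_0$, we get $M^3\leq V$ from (\ref{cube}), and
$$L^3-(L-M)^3\geq M\cdot L^2=M_W\cdot A^2+M_{W'}\cdot A'^2>0.$$
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{split}, a very general fibre has an ample line bundle $L_0$ with $L_0^3\leq V$. By \cite{KoMa}, Calabi-Yau threefolds with such a line bundle are the fibres of finitely many smooth projective families over connected bases. The fibres of each family are diffeomorphic, by Ehresmann's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tyurin}]
After shrinking the disc, a Tyurin degeneration is given by a holomorphic arc in an irreducible component of a Hilbert scheme. By Artin approximation \cite{Ar}, there is a map from a pointed smooth algebraic curve to the same component which agrees with this arc to first order. The new family has the same central fibre, and its total space is smooth along that fibre. So its general fibres are smooth. They are deformation equivalent to the original smooth fibres, because the smooth members of an irreducible component form a connected family.

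Near the central fibre, the new family is a semistable minimal model whose dual complex is a single edge. Hence Theorem \ref{main} applies.
\end{proof}

\end{document}
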